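# Tacnode universality for lozenge tilings of polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider uniformly random lozenge tilings of a simply connected polygon in which two liquid regions touch at a soft tacnode. We prove that the lattice paths near that point converge to the asymmetric tacnode process of Ferrari and Vető. The hypotheses on the rest of the arctic curve are those of the known Airy and Pearcey universality theorems. We also extend the Aggarwal–Huang theorems on Airy statistics and height concentration to polygons with soft tacnodes. The proof shows that the tiling is, up to a negligible error, a pair of independent tilings of smaller polygons conditioned not to meet.

## 1. Introduction

The *universal edge fluctuation conjecture* concerns uniformly random lozenge tilings of large polygons. It says that the local statistics at a point of the arctic curve depend only on the geometric type of that point; see [ADPZ, §9], [Go, Lecture 19] and [HYZ, §1]. Three cases are known:

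- Tangency points with the boundary give the GUE-corners process (Aggarwal–Gorin [AG]).
- Smooth points give the Airy line ensemble (Huang [H1], Aggarwal–Huang [AH1]).
- Ordinary cusps give the Pearcey process (Huang–Yang–Zhang [HYZ]).

The last two theorems impose four conditions on the arctic curve, the first being that it has no tacnode. Universality at tacnodes is posed as an open problem in [HYZ, §1].

The tacnode process has so far been obtained in particular exactly solvable models. These include random walks [AFM], two groups of Brownian bridges [DKZ, Jo, FV1], the double Aztec diamond [AJM1] and Brownian motions on a circle [LW]. Huang's recent analysis of the inverse Kasteleyn matrix of polygons [H2] assumes a connected liquid region. By Lemma 10 below, this excludes the tacnodes considered here.

**What is new.**

1. We prove the soft tacnode case of the conjecture, under the other three conditions of [AH1, HYZ] (Theorem 1(a)). Any number of soft tacnodes is allowed.
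2. We extend the Airy limit and the height concentration of [AH1] to these polygons. We also show that the limits at distinct points are independent (Theorem 1(b)–(d)).
3. We treat the critical window in which the two parts of the polygon slide relative to each other. There we also find the limiting ratio of partition functions (Theorem 2).
4. We identify the tacnode process with two independent Airy line ensembles conditioned not to meet (Theorem 3).

We do not treat split tacnodes or cuspidal turning points, where different processes are expected.

**Method.** Ferrari and Vető [FV1], building on Johansson [Jo], write the tacnode kernel in terms of two differently scaled Airy edges. The edges are coupled through an Airy resolvent whose determinant is a Tracy–Widom value $F_2(\tilde\sigma)>0$. We read this number as the probability that two independent edges avoid each other. (A related one-sided conditioning appears in [FV2].) In this form the idea needs no formula for the finite system, because conditioning on an event of positive probability preserves rigidity estimates.

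To apply it, we must show that every polygon can be cut at a soft tacnode into two polygons with the expected limit shapes (Section 7). We must also show that almost every tiling respects the cut (Section 6). For the second step we use polynomial mixing of the Glauber dynamics, a tool that [AH1] used in a different way.

## 2. Setting and results

### 2.1 Tilings and limit shapes

We use coordinates $(x,t)$ and call $t$ time. The triangular lattice has vertex set $\mathbb Z^2$ and edge directions $(1,0)$, $(0,1)$, $(1,1)$, called horizontal, vertical and diagonal. A *polygon* is a closed Jordan region bounded by finitely many segments in these directions. It is *rational* if its vertices lie in $\mathbb Q^2$, and a *lattice polygon* if they lie in $\mathbb Z^2$. We write $P^\circ$ for the interior of $P$.

Let $\mathcal N$ be the triangle with vertices $(0,0),(1,0),(1,-1)$. A Lipschitz function $H$ on a polygon is *admissible* if $\nabla H\in\mathcal N$ almost everywhere. Along segments in the polygon,

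$$H \text{ is nondecreasing in the directions } (1,0),\ (1,1),\ (0,-1). \tag{2.1}$$

We say $H$ has *natural boundary values* if it is constant on each non-horizontal side and has $\partial_xH=1$ on each horizontal side. Our polygons are assumed to carry such a function.

Tilings of a lattice polygon correspond to *height functions*. These are admissible functions with natural boundary values that are integer at vertices and linear on faces.

A horizontal edge is *occupied* if the height increases along it. We identify such an edge with its left endpoint. The lozenges with two horizontal sides link the occupied edges into paths with steps $0$ or $1$. Thus tilings also correspond bijectively to *path systems*: families of edge-disjoint paths in the polygon whose endpoints are exactly the horizontal boundary edges. A *flip* changes the height at one interior vertex, so it moves one edge of one path by one unit.

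Put $L(u)=-\int_0^u\log|2\sin z|\,dz$ and

$$\psi(a,b)=\tfrac1\pi\big[L(\pi(1-a))+L(-\pi b)+L(\pi(a+b))\big],\qquad \mathcal E(H)=\int\psi(\nabla H).$$

The function $\psi$ is concave on $\mathcal N$, and $\psi(0)=0$. The *limit shape* $H^*$ of $P$ is the unique admissible maximizer of $\mathcal E$ with the natural boundary values [CKP, DS].

The *liquid region* $\mathfrak L$ is the open set where $\nabla H^*$ lies in the interior of $\mathcal N$. The *arctic curve* $\mathfrak A=\partial\mathfrak L$ is algebraic, and its singularities are finitely many cusps and tacnodes [KO, ADPZ]. A *tangency point* is a point of $\mathfrak A$ whose tangent is a lattice direction. A *regular point* is a smooth point of $\mathfrak A$ that is not a tangency point.

Finally, $K(P)$ is the compact set of points of $P$ near which $H^*$ is not constant. It contains $\overline{\mathfrak L}$ and all horizontal sides.

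### 2.2 Local pictures and hypotheses

Let $p=(x_*,t_*)$ and $h=H^*(p)$. Let $B=\{|t-t_*|\le\varepsilon_0,\ |x-x_*|\le2\varepsilon_0\}\subset P^\circ$ be a small box. Consider smooth curves

$$\gamma_\pm(t)=\ell(t)\pm q_\pm(t-t_*)^2+O(|t-t_*|^3),\qquad \ell(t)=x_*+l(t-t_*), \tag{2.2}$$

with $0<l<1$ and $q_\pm>0$. We take $\varepsilon_0$ so small that $\gamma_-<\ell<\gamma_+$ for $0<|t-t_*|\le\varepsilon_0$.

After a symmetry of the lattice, a regular point has the *standard form* (see [AH1, §2])

$$\mathfrak L\cap B=\{x<\gamma_-(t)\}\cap B,\qquad H^*=h\text{ on }B\setminus\mathfrak L. \tag{2.3}$$

A tacnode is *soft* if, after a symmetry of the lattice, it has the standard form

$$\mathfrak L\cap B=\{x<\gamma_-(t)\text{ or }x>\gamma_+(t)\}\cap B,\qquad H^*=h\text{ on }B\setminus\mathfrak L. \tag{2.4}$$

So the same frozen phase lies on both sides of $p$, and the common tangent is not a lattice direction. At a *split* tacnode the two frozen phases differ. The terminology is from [AJM2].

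**Assumption A.** The liquid region is nonempty, and:

1. Every tacnode of $\mathfrak A$ is soft.
2. No cusp is a tangency point.
3. There is a lattice direction to which no line through two distinct cusps is parallel.
4. Every point of $\mathfrak A\cap\partial P$ is a tangency point, and $\nabla H^*$ is continuous at every point of $\mathfrak A$ that is not a tangency point.

The hypothesis of [AH1, HYZ] is obtained by replacing item 1 with "there are no tacnodes".

Let $H_n$ be the height function of a uniform tiling of $nP$, normalized to equal $nH^*(\cdot/n)$ on the boundary. At a point in standard form, let $y_j(t)$ be the edge of $nB$ at time $t$ along which $H_n$ rises from $\lfloor nh\rfloor+j-1$ to $\lfloor nh\rfloor+j$. Here $j\le0$ at a regular point and $j\in\mathbb Z$ at a tacnode. Interpolate linearly in $t$ and set

$$X^n_j(\tau)=\frac{y_j(nt_*+rn^{2/3}\tau)-nx_*-lrn^{2/3}\tau}{s\,n^{1/3}},\qquad r=\Big(\frac{l(1-l)}{2q_-^2}\Big)^{1/3},\quad s=q_-r^2. \tag{2.5}$$

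The symbol $\Rightarrow$ denotes convergence in law, locally uniformly in $(j,\tau)$. Values left undefined by (2.5) play no role in it. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-\infty})$, meaning $O(n^{-C})$ for every $C$.

### 2.3 The limit

Let $R=(R_0>R_{-1}>\cdots)$ be the parabolic Airy line ensemble, indexed by $j\le0$. For each $\tau$, the variable $R_0(\tau)+\tau^2$ has the GUE Tracy–Widom distribution $F_2$. Let $R'$ be an independent copy of $R$. For $\lambda>0$ and $\sigma\in\mathbb R$ put

$$U_j(\tau)=R_j(\tau)-\sigma\quad(j\le0),\qquad V_j(\tau)=\sqrt\lambda\,\sigma-\lambda^{-1/6}R'_{1-j}(\lambda^{1/3}\tau)\quad(j\ge1),$$

$$G=\inf_{\tau\in\mathbb R}\big(V_1(\tau)-U_0(\tau)\big),\qquad \tilde\sigma=\lambda^{1/6}(1+\sqrt\lambda)^{2/3}\sigma .$$

The *tacnode line ensemble* $\mathcal T^{\lambda,\sigma}$ is the $\mathbb Z$-indexed family $(U,V)$ conditioned on $G>0$.

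### 2.4 Results

**Theorem 1.** Let $P$ be a rational polygon satisfying Assumption A. Let $n\to\infty$ through the integers for which $nP$ is a lattice polygon.

**(a)** At every soft tacnode, $X^n\Rightarrow\mathcal T^{\lambda,0}$ with $\lambda=(q_+/q_-)^2$.

**(b)** At every regular point, $X^n\Rightarrow R$.

**(c)** For every $\delta>0$ the following holds w.o.p. At every vertex $v$ we have $|H_n(v)-nH^*(v/n)|\le n^\delta$. Moreover $H_n(v)=nH^*(v/n)$ whenever $\operatorname{dist}(v,n\mathfrak L)>n^{1/3+\delta}$.

**(d)** At finitely many distinct soft tacnodes and regular points, the convergence is joint and the limits are independent.

For the critical window, let $Q_-,Q_+$ be translates of rational polygons satisfying Assumption A, and put $K_\pm=K(Q_\pm)$. We assume the following.

- **(G1)** $K_-\cap K_+=\{p\}$, and $p$ is a regular point of both arctic curves. In a box $B$ around $p$, the two liquid regions are $\{x<\gamma_-(t)\}$ and $\{x>\gamma_+(t)\}$, with $\gamma_\pm$ as in (2.2). Each limit shape is constant on the part of $B$ outside its liquid region.
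- **(G2)** $D_n^\pm=nQ_\pm+(a_n^\pm,b_n^\pm)$ are lattice polygons, with $a_n^\pm,b_n^\pm=O(n^{1/3})$. Their union $D_n$ is a polygon, and $\operatorname{dist}(nK_\pm,\,D_n\setminus D_n^\pm)\ge cn$ for some $c>0$.
- **(G3)** With $\lambda=(q_+/q_-)^2$,
$$\frac{a_n^--lb_n^-}{sn^{1/3}}\to-\sigma,\qquad \frac{a_n^+-lb_n^+}{sn^{1/3}}\to\sqrt\lambda\,\sigma .$$

In a tiling of $D_n$, let $y_0>y_{-1}>\cdots$ be the positions in $nB$ of the paths starting on horizontal sides of $D_n^-$. Let $y_1<y_2<\cdots$ be those of the paths starting on horizontal sides of $D_n^+$. Define $X^n$ by (2.5). Write $Z(D)$ for the number of tilings of $D$.

**Theorem 2.** Under (G1)–(G3), the uniform tiling of $D_n$ satisfies $X^n\Rightarrow\mathcal T^{\lambda,\sigma}$, and

$$\frac{Z(D_n)}{Z(D_n^-)\,Z(D_n^+)}\longrightarrow F_2(\tilde\sigma).$$

Every tacnode in Theorem 1 can be perturbed in this way, with any $\sigma\in\mathbb R$ (Section 9). The last theorem says that the limit is the conjectured process.

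**Theorem 3.** We have $\mathbb P(G>0)=F_2(\tilde\sigma)$. Let $\mathcal L^{\lambda,\sigma}_{\rm tac}$ be the extended tacnode kernel of [FV1]. For every finite union $E$ of sets $\{\tau\}\times[\xi,\xi']$,

$$\mathbb P\big(\text{no curve of }\mathcal T^{\lambda,\sigma}\text{ meets }E\big)=\det\big(1-\mathcal L_{\rm tac}^{\lambda,\sigma}\big)_{L^2(E)} .$$

## 3. Results used from the literature

**(Q1) Variational principle** [CKP, DS]. For a rational polygon, $n^{-1}H_n(n\,\cdot)\to H^*$ uniformly, in probability.

**(Q2) Polygons without tacnodes** [AH1, Theorems 2.10 and 3.10]. Parts (b) and (c) of Theorem 1 hold if $P$ satisfies Assumption A and has no tacnode.

**(Q3) Polynomial mixing** [LRS, RT]. The single-flip Glauber dynamics on the tilings of a lattice polygon has the uniform stationary law. Its mixing time is bounded by a universal polynomial in the diameter.

**(Q4) The Airy line ensemble** [CH]. The curves of $R$ are strictly ordered and have the Brownian Gibbs property with variance $2$. That is, given everything else, the top $k$ curves on an interval are Brownian bridges conditioned to avoid one another and the next curve.

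The *$n$-watermelon* consists of $n$ non-colliding standard Brownian bridges from $0$ to $0$ on $[0,1]$. It converges to $R$ when time is written as $\frac12(1+\tau n^{-1/3})$ and position as $\sqrt n+\frac12\xi n^{-1/6}$.

**(Q5) Composition law** (see [DOV]). For $u>0$, the variable $(1+u)^{-1/3}\sup_\tau\big[R_0(\tau)+u^{1/3}R_0'(u^{-2/3}\tau)\big]$ has distribution $F_2$.

**(Q6) Strong characterization** [AH2]. Let $(X_j)_{j\le0}$ be a Brownian Gibbs ensemble with variance $2$ such that $\{X_0(\tau)+\tau^2\}_{\tau\in\mathbb R}$ is tight. Then $X$ has the law of $(R_j(\tau)+\alpha\tau+\beta)$, for some random $(\alpha,\beta)$ independent of $R$.

**(Q7) The Brownian tacnode** [FV1, Theorem 1.1]. Put $a_1=-(\sqrt n+\frac\sigma2n^{-1/6})$ and $a_2=-\sqrt\lambda\,a_1$. Take $n$ Brownian bridges from $a_1$ to $a_1$ and $\lfloor\lambda n\rfloor$ from $a_2$ to $a_2$, all conditioned not to collide. Write time as $\frac12(1+\tau n^{-1/3})$ and position as $\frac12\xi n^{-1/6}$. Then the gap probabilities converge to $\det(1-\mathcal L^{\lambda,\sigma}_{\rm tac})_{L^2(E)}$.

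Taking $u=\lambda^{-1/2}$ in (Q5) shows that $G$ has the law of $(1+\sqrt\lambda)\sigma-(1+\lambda^{-1/2})^{1/3}\zeta$, where $\zeta$ has distribution $F_2$. Hence

$$\mathbb P(G=0)=0,\qquad \mathbb P(G>0)=F_2(\tilde\sigma)>0. \tag{3.1}$$

Call a rational polygon, or a translate of one, **good** if it satisfies Assumption A and conclusions (b) and (c) of Theorem 1.

## 4. Probabilistic lemmas

Let $p$ be a regular point of a good polygon, in standard form. Let $\Omega_n$ be the event that $H_n=nh$ on the rightmost column of $nB$ and $H_n\le nh-\sqrt n$ on the leftmost column. By (c), $\mathbb P(\Omega_n)\to1$. On $\Omega_n$, for fixed $k$ and large $n$, the paths $y_0,\dots,y_{-k}$ cross $nB$ from bottom to top. No edge of $nB$ to the right of $y_0$ is occupied.

Let $J$ be a lattice time interval within distance $o(n)$ of $nt_*$. Condition on the whole path system except $y_0,\dots,y_{1-k}$ in the interior of $J$. Suppose that $\Omega_n$ holds and that $y_0=nx_*+o(n)$ at the initial time of $J$. Then these paths cannot reach the right side of $nB$ during $J$. This gives the following.

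> **Resampling property.** On $J$, the paths $y_0,\dots,y_{1-k}$ are independent uniform Bernoulli bridges, conditioned to avoid one another and to stay to the right of $y_{-k}$.

The first lemma uses a last-exit argument of the kind found in [CH].

**Lemma 4 (no return).** Let $Y_n$ be one of the following:

- $X_0^n$ at a regular point of a good polygon, with any $m_n\to\infty$ such that $m_n=o(n^{1/3})$;
- the rescaled top curve of the $n$-watermelon, with $m_n=n^{1/3}$.

Then for every $M$,

$$\lim_{T\to\infty}\limsup_{n\to\infty}\mathbb P\Big(\sup_{T\le|\tau|\le m_n}Y_n(\tau)>-M\Big)=0. \tag{4.1}$$

*Proof.* We treat positive times; negative times are handled in the same way. Let $T\ge M$. In the lattice case, round $0$, $T$ and $m_n$ to lattice times, and let $\Theta$ be the set of lattice times in $[T,m_n]$. In the Brownian case, let $\Theta$ be any finite subset of $[T,m_n)$.

Fix $\theta\in\Theta$. Consider the event that $|Y_n(0)|\le T$ and that $\theta$ is the last time in $\Theta$ with $Y_n(\theta)>-M$. In the lattice case intersect it with $\Omega_n$. This event does not depend on the top curve inside $(0,\theta)$.

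Given everything else, that piece of the curve is a bridge conditioned on an increasing event. It therefore dominates the free bridge. This is the FKG inequality in the lattice case and the monotone coupling of [CH] in the Brownian case.

At time $T$ the free bridge has mean at least $-T$ and variance $O(T)$. (A uniform Bernoulli bridge has variance at most $m/4$ after $m$ steps.) By Chebyshev's inequality, $Y_n(T)\ge-T-C\sqrt T$ with conditional probability at least $1/2$. Summing over $\theta$ gives

$$\mathbb P\big(\max_\Theta Y_n>-M\big)\le2\,\mathbb P\big(Y_n(T)\ge-T-C\sqrt T\big)+\mathbb P(|Y_n(0)|>T)+o(1).$$

In the Brownian case there is no $o(1)$ term, and we let $\Theta$ increase to a dense set. As $n\to\infty$ the right side tends to $2\,\mathbb P(\zeta\ge T^2-T-C\sqrt T)+\mathbb P(|\zeta|>T)$. This tends to $0$ as $T\to\infty$. ∎

**Lemma 5 (conditioning).** Suppose that $(U^n,V^n)\Rightarrow(U,V)$, and that $U_0^n$ and $-V_1^n$ satisfy (4.1). Put $G_n=\min_{|\tau|\le m_n}(V_1^n-U_0^n)$. Then $\mathbb P(G_n>0)\to F_2(\tilde\sigma)$. Conditionally on $G_n>0$, we have $(U^n,V^n)\Rightarrow\mathcal T^{\lambda,\sigma}$.

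*Proof.* Let $G_{n,T}$ and $G_T$ be the minima over $[-T,T]$. For fixed $T$ we have $(U^n,V^n,G_{n,T})\Rightarrow(U,V,G_T)$. Also $G_T\downarrow G$, and

$$\mathbb P(G_n\ne G_{n,T})\le\mathbb P\big(V_1^n(0)-U_0^n(0)>M\big)+\mathbb P\Big(\min_{T\le|\tau|\le m_n}(V_1^n-U_0^n)\le M\Big).$$

The right side vanishes when $n$, then $T$, then $M$ tend to infinity. Hence $(U^n,V^n,G_n)\Rightarrow(U,V,G)$. Now apply (3.1). ∎

**Lemma 6 (decorrelation).** Let $p$ be a regular point of a good polygon, and let $\rho>0$. Let $\mathcal G_n$ be generated by the heights outside the disc of radius $\rho n$ about $np$. Then $\mathbb E[F(X^n)\mid\mathcal G_n]\to\mathbb EF(R)$ in $L^1$ for every bounded continuous $F$.

*Proof.* It suffices to show that $X^n\Rightarrow R$ conditionally on $A_n$, whenever $A_n\in\mathcal G_n$ and $\mathbb P(A_n)\ge c>0$ along a subsequence. These conditional laws are tight, and any limit point $\nu$ satisfies

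$$\nu\le c^{-1}\operatorname{Law}(R). \tag{4.2}$$

In particular the curves are strictly ordered under $\nu$.

Fix $k$ and a compact interval of $\tau$. Outside an event of probability $o(1)$, resampling the top $k$ paths on this interval changes heights only inside the disc. So the resampling property also holds given $A_n$.

Since $l(1-l)r/s^2=2$, the rescaled Bernoulli bridges converge to Brownian bridges of variance $2$. For strictly ordered limiting boundary data, the avoidance event has positive probability and its boundary has probability zero. The conditioned bridges therefore converge whenever their boundary data converge to such data. By Skorokhod's representation, $\nu$ has the Brownian Gibbs property.

By (4.2), $\{X_0(\tau)+\tau^2\}_\tau$ is tight under $\nu$. So (Q6) applies, and the same tightness forces $\alpha=0$. For $\eta>0$ and all $y$, (4.2) gives

$$\mathbb P(\beta>\eta)\,\mathbb P(\zeta>y-\eta)\le\mathbb P(\zeta+\beta>y)\le c^{-1}\mathbb P(\zeta>y).$$

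The upper tail of $F_2$ decays faster than any exponential, so $\mathbb P(\beta>\eta)=0$. The lower tail gives $\mathbb P(\beta<-\eta)=0$ in the same way. Thus $\nu=\operatorname{Law}(R)$. ∎

**Lemma 7 (no bottleneck).** Let $\mu_n$ be the uniform measure on the tilings of a lattice polygon of diameter $O(n)$. Let $\mathcal S_n$ be a nonempty set of tilings, and let $\partial\mathcal S_n\subset\mathcal S_n$ consist of those from which one flip leads out of $\mathcal S_n$. If $\mu_n(\partial\mathcal S_n\mid\mathcal S_n)=O(n^{-\infty})$, then $\mu_n(\mathcal S_n^c)=O(n^{-\infty})$.

*Proof.* Start the Glauber dynamics from $\mu_n(\cdot\mid\mathcal S_n)$. At every step its law is at most $\mu_n/\mu_n(\mathcal S_n)$. So it leaves $\mathcal S_n$ within $N$ steps with probability at most $N\mu_n(\partial\mathcal S_n\mid\mathcal S_n)$. By (Q3), for some $N$ polynomial in $n$ its law after $N$ steps is within $2^{-n}$ of $\mu_n$. Hence $\mu_n(\mathcal S_n^c)\le N\mu_n(\partial\mathcal S_n\mid\mathcal S_n)+2^{-n}$. ∎

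## 5. Proof of Theorem 3

The first claim is (3.1).

The system in (Q7) is a pair of independent watermelons, based at $a_1$ and $a_2$, conditioned not to meet. The corresponding statement for distinct starting and ending points is immediate. It survives when the points of each group merge, because two independent watermelons almost surely do not touch without crossing: their extreme curves are locally absolutely continuous with respect to Brownian motion.

Use the coordinates of (Q7). By (Q4), the lower watermelon converges to $U$. Applying (Q4) with $\lfloor\lambda n\rfloor$ in place of $n$ shows that the upper one converges to $V$. By Lemmas 4 and 5 with $m_n=n^{1/3}$, the conditioned system converges to $\mathcal T^{\lambda,\sigma}$.

The law of $\mathcal T^{\lambda,\sigma}$ is absolutely continuous with respect to that of $(U,V)$. So at a fixed time its curves tend to $\pm\infty$ as $j\to\pm\infty$, and almost surely none passes through an endpoint of an interval of $E$. The gap probabilities therefore converge to those of $\mathcal T^{\lambda,\sigma}$, and (Q7) identifies them. ∎

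## 6. Gluing two good polygons

**Proposition 8.** Assume (G1)–(G3), with $Q_\pm$ good. Let $\omega^\pm$ be independent uniform path systems of $D_n^\pm$, and let $E_n$ be the event that they share no edge.

1. $\mathbb P(E_n)\to F_2(\tilde\sigma)$. Up to probability $O(n^{-\infty})$, the event $E_n$ is determined by the two height functions in $nB$, however small the box $B$ is.
2. Given $E_n$, the union $\omega^-\cup\omega^+$ is a path system of $D_n$. Its law is within total variation distance $O(n^{-\infty})$ of the uniform law.
3. The conclusions of Theorem 2 hold.
4. Let $A_n$ be events of probability bounded below that are determined by the heights outside the disc of radius $\rho n$ about $np$. Then $X^n\Rightarrow\mathcal T^{\lambda,\sigma}$ also conditionally on $A_n$.

*Proof. Part 1.* Let $U^n,V^n$ be the paths of $\omega^-,\omega^+$ in $nB$, rescaled by (2.5). The lattice reflection $(x,t)\mapsto(t-x,t)$ exchanges left and right and replaces $l$ by $1-l$. So the scaling constants belonging to $Q_+$ are $r\lambda^{-1/3}$ and $s\lambda^{-1/6}$. By (b) for $Q_\pm$ and (G3), we get $(U^n,V^n)\Rightarrow(U,V)$. By Lemma 4, the hypotheses of Lemma 5 hold with $m_n=n^{1/12}$.

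Apply (c) with $\delta=1/12$. W.o.p.,

$$\text{every path of }\omega^\pm\text{ lies within distance }O(n^{5/12})\text{ of }nK_\pm. \tag{6.1}$$

Work on the event given by (c). By (G1) and (2.2), a shared edge must lie in $nB$ at a time with $|t-nt_*|=O(n^{17/24})$. This is well inside the window $|\tau|\le m_n$, which corresponds to $|t-nt_*|\le rn^{3/4}$. At the ends of the window we have $y_0<y_1$. The difference $y_1-y_0$ changes by at most one per step, so it cannot become negative without vanishing. Therefore $E_n=\{G_n>0\}$ on this event, and Lemma 5 gives part 1.

*Parts 2 and 3.* The horizontal sides of $Q_\pm$ form a compact subset of $K_\pm\setminus\{p\}$. By (G2), the horizontal boundary edges of $D_n^\pm$ remain boundary edges of $D_n$. By (G1), these two sets of edges are disjoint. Conversely, every boundary edge of $D_n$ is a boundary edge of one of the pieces.

Hence, on $E_n$, the union $\omega^-\cup\omega^+$ is a path system of $D_n$. It determines the pair $(\omega^-,\omega^+)$, since the starting edge of a path tells which piece the path belongs to. Let $\mathcal S_n$ be the set of tilings obtained in this way. Given $E_n$ the union is uniform on $\mathcal S_n$, and

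$$|\mathcal S_n|=Z(D_n^-)\,Z(D_n^+)\,\mathbb P(E_n). \tag{6.2}$$

On (6.1), the paths of $\omega^\pm$ are at distance at least $cn/2$ from $D_n\setminus D_n^\pm$. One flip then cannot move a path out of its own piece, so the union is not in $\partial\mathcal S_n$. Since $\mathbb P(E_n)$ is bounded below, $\mu_n(\partial\mathcal S_n\mid\mathcal S_n)=O(n^{-\infty})$. Lemma 7 gives part 2. Part 3 follows from part 2, (6.2) and Lemma 5.

*Part 4.* Extend the height function $H_n^\pm$ of $\omega^\pm$ to $D_n$ so that it is locally constant off $D_n^\pm$. Up to a deterministic constant, the union has height function $H_n^-+H_n^+$. So on $E_n$ the event $A_n$ corresponds to an event $A_n'$ determined by $H_n^\pm$ outside the disc. By parts 1 and 2, $\mathbb P(A_n')$ is bounded below.

By independence and Lemma 6,

$$\mathbb E[F(U^n)F'(V^n)\mid A_n']\to\mathbb EF(U)\,\mathbb EF'(V)$$

for bounded continuous $F,F'$. Thus $(U^n,V^n)\Rightarrow(U,V)$ given $A_n'$. The bound (4.1) also survives this conditioning. Apply Lemma 5 under $\mathbb P(\cdot\mid A_n')$ and use part 2. ∎

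## 7. Cutting a polygon at a tacnode

In this section $P$ is a lattice polygon satisfying Assumption A, and $p$ is a soft tacnode in standard form. We measure time from $t_*$ and subtract $h$ from $H^*$. Thus $p$ is at time $0$ and $H^*(p)=0$.

Two symmetries preserve admissibility, natural boundary values and $\mathcal E$:

- the reflection $H\mapsto-H(t-x,t)$, which exchanges left and right;
- the rotation $H\mapsto-H(-x,-t)$, which reverses time.

### 7.1 The frozen region at a tacnode reaches the boundary

A *gap* at time $t$ is a segment $[a,b]\times\{t\}\subset P^\circ$, with $a\le b$, such that $H^*=0$ on it, $H^*<0$ immediately to its left, and $H^*>0$ immediately to its right.

Given a gap, choose a thin rectangle around it in $P^\circ$, with $H^*<0$ on its left side and $H^*>0$ on its right side. By (2.1), the rectangle contains exactly one gap at each of its times. The endpoints of these gaps are nondecreasing $1$-Lipschitz functions of time.

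Since $\partial_xH^*>0$ in $\mathfrak L$, the segments $[\gamma_-(t),\gamma_+(t)]$ of (2.4) are gaps. We continue them to a maximal interval $[0,t_1)$ and keep the notation $\gamma_\pm$.

**Lemma 9.** Near any time at which $\gamma_-<\gamma_+$, the function $\gamma_-$ is concave and $\gamma_+$ is convex.

*Proof.* By reflection it suffices to treat $\gamma_-$. Choose a small rectangle in $P^\circ$ on which $H^*\le0$, with the graph of $\gamma_-$ strictly between its left and right sides.

Suppose $\gamma_-$ is not concave there. Shifting a chord slightly to the left, we find times $t'<t''<t'''$ and an affine function $m$, with slope in $[0,1]$, such that

$$m(t')<\gamma_-(t'),\qquad m(t'')>\gamma_-(t''),\qquad m(t''')<\gamma_-(t''').$$

Let $W$ be the part of the rectangle with $t'\le t\le t'''$. On the compact set $\partial W\cap\{x\le m(t)\}$ we have $H^*<0$. So for small $\rho>0$, the admissible affine function $A=\rho\,(x-m(t))$ satisfies $A\ge H^*$ on all of $\partial W$.

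The set $\{H^*>A\}\cap W$ is open and contains $(\gamma_-(t''),t'')$. The mean of $\nabla H^*$ over this set is $\nabla A$, because $(H^*-A)_+$ vanishes on $\partial W$. By Jensen's inequality, replacing $H^*$ with $\min(H^*,A)$ in $W$ does not decrease $\mathcal E$. This contradicts uniqueness of the maximizer. ∎

**Lemma 10.** There is a simple piecewise linear arc $\Gamma$ through $p$ with the following properties.

1. Its endpoints lie in the relative interiors of non-horizontal sides of $P$, and the rest of it lies in $P^\circ$.
2. $H^*=0$ on a neighbourhood in $P$ of $\Gamma\setminus\{p\}$.
3. For some $\varepsilon\in(0,\varepsilon_0/2)$, the set $\Gamma\cap\{|t|\le2\varepsilon\}$ is a graph $x=g(t)$ in $B$. Here $g=\ell$ near $0$, $g<\ell$ at $t=\pm\varepsilon$, and $g>\ell$ at $t=\pm2\varepsilon$.

*Proof.* The width $\gamma_+-\gamma_-$ vanishes at $0$ and is positive just after $0$. By Lemma 9 it is convex as long as it is positive. So it increases on $[0,t_1)$, and the gaps converge to a segment $I=[a,b]\times\{t_1\}$ with $a<b$. Put $O=\{0<t<t_1,\ \gamma_-(t)<x<\gamma_+(t)\}$. Then $H^*=0$ on $\overline O$.

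The segment $I$ meets $\partial P$. Otherwise, for small $0<u<\eta$, (2.1) gives $H^*(a-\eta,t_1)\le H^*(a-\eta,t_1-u)<0$. By reflection, $H^*>0$ just to the right of $I$. Then $I$ is a gap, contradicting maximality of $t_1$.

We claim that at some $z\in I\cap\partial P$ there is a small sector in $P$ on which $H^*=0$, bounded by a piece of $I$ and by a non-horizontal side of $P$. Denote the six lattice rays from $z$ by E, NE, N, W, SW, S. Exactly two of them start along $\partial P$.

*Case 1: some $z$ in the relative interior of $I$ lies on $\partial P$.* A lower half-disc at $z$ lies in $O$. Neither E nor W is a boundary ray, because $H^*$ is constant on $I$. So the boundary rays are NE and N, and the sector between E and NE lies in $P$.

*Case 2: only endpoints of $I$ lie on $\partial P$.* By reflection take $z=(a,t_1)$. The rays E and S start in $P^\circ$; the ray S does so because it runs through gaps.

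Suppose the boundary rays were W and SW. Then $H^*=0$ along SW. For $t$ just below $t_1$, the horizontal segment from the ray SW to $(\gamma_-(t),t)\in P^\circ$ lies in $P$ and has positive length. By (2.1), $H^*$ vanishes on it. This contradicts the definition of a gap. Hence the first boundary ray counterclockwise from E is NE or N, and the sector between E and that ray lies in $P$.

In both cases take a point of the sector near $z$. Moving down from it we reach $I$, so $H^*\le0$ there by (2.1). Moving left we reach the boundary ray, on which $H^*=0$, so $H^*\ge0$ there. This proves the claim.

Thus $O$ extends to a connected open subset of $P^\circ\cap\{t>0\}$ on which $H^*=0$. This set contains an open half-disc centred at an interior point of a non-horizontal side. Rotation gives a similar set in $\{t<0\}$.

Choose a piecewise linear $g$ as in property 3, with $\gamma_-<g<\gamma_+$ for $t\neq0$. Continue its graph to $\partial P$ through these two sets, staying in $\{|t|>2\varepsilon\}$. ∎

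Since $H^*$ vanishes on a side of $P$, it takes integer values at the lattice points of $\partial P$.

The arc $\Gamma$ divides $P$ into two closed Jordan regions $P^-$ and $P^+$, with $P^-$ on the left near $p$. Put

$$H_\pm=H^*\,\mathbf 1_{P^\pm},\qquad K_\pm=K(P)\cap P^\pm .$$

The functions $H_\pm$ are admissible on $P$, and $H^*=H_-+H_+$. The support of $\nabla H_\pm$ is $K_\pm$, and $K_-\cap K_+=\{p\}$.

### 7.2 The two pieces and their limit shapes

In a thin collar of $\Gamma$ inside $P^+\setminus\Gamma$, choose a simple crosscut $C$ of $P$ with rational vertices and only vertical and diagonal segments. It should end on the same two sides as $\Gamma$. A path in a sufficiently fine grid spanned by $(0,1)$ and $(1,1)$ will do.

Let $Q_-$ be the rational polygon cut off by $C$ that contains $P^-$. Its horizontal sides are the horizontal sides of $P$ lying in $P^-$. The function $H_-$ has natural boundary values on $Q_-$, and

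$$\operatorname{dist}(K_-,\,P\setminus Q_-)>0. \tag{7.1}$$

For $w\ge0$ put $W_w=\{(x,t)\in B:|t|\le\varepsilon,\ x\ge\ell(t)-w\}$. By Lemma 10(3), the top, bottom and right sides of $W_0$ lie in $P^+\setminus\Gamma$. Also $K_+\cap\Gamma=\{p\}$. So if the collar is thin enough and $w$ is small,

$$Q_-\text{ misses the top, bottom and right sides of }W_w,\qquad Q_-\cap K_+\subset W_0. \tag{7.2}$$

Define $Q_+$ by reflection, using $2\varepsilon$ in place of $\varepsilon$.

The next lemma says that one liquid region does not expand when the other is removed.

**Lemma 11.** The limit shape of $Q_\pm$ is $H_\pm$.

*Proof.* We treat $Q_-$.

*Step 1: the entropy at low density.* We have $L(\pi-u)=-L(u)$ and $L(u)=u-u\log(2u)+O(u^3)$. So for $(a,b)\in\mathcal N$ and $\rho\to0$,

$$\psi(\rho a,\rho b)=\rho\,\psi_0(a,b)+O(\rho^3),\qquad \psi_0(a,b)=a\log a+b\log(-b)-(a+b)\log(a+b).$$

Concavity and $\psi(0)=0$ give $\psi\le\psi_0$. Gibbs' inequality gives $\psi_0\le\Lambda$, where $\Lambda(a,b)=b\log l-(a+b)\log(1-l)$, with equality at $(1,-l)$. Thus $d=\Lambda-\psi$ satisfies

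$$d\ge0\ \text{ on }\mathcal N,\qquad d(0)=0,\qquad d(\rho,-\rho l)\le C_1\rho^3. \tag{7.3}$$

Since $\Lambda$ is linear, $\int_{Q_-}\Lambda(\nabla H)$ depends only on the boundary values of $H$.

*Step 2: a competitor.* Let $\widetilde H$ be the limit shape of $Q_-$, with the boundary values of $H_-$. Suppose $\widetilde H\ne H_-$. Then

$$\Delta=\mathcal E(\widetilde H)-\mathcal E(H_-)>0,\qquad M=\|\widetilde H-H_-\|_\infty>0 .$$

By concavity, $H_\theta=(1-\theta)H_-+\theta\widetilde H$ satisfies $\mathcal E(H_\theta)\ge\mathcal E(H_-)+\theta\Delta$.

Fix a small $\rho>0$, put $w=2M\theta/\rho$, and take $\theta$ small. Define the admissible ramp $\Phi(x,t)=\rho\min(x-\ell(t),0)$ and set

$$H'=\max(H_\theta,\Phi)\ \text{ on }Q_-\cap W_w,\qquad H'=H_\theta\ \text{ on }Q_-\setminus W_w.$$

We check that $H'$ is continuous. In the strip $\{|t|\le\varepsilon,\ \ell(t)-w\le x\le\ell(t)\}$, the gradient of $H_-$ vanishes outside distance $O(\sqrt w)$ of $p$, by (2.2). By Assumption A(4), $\nabla H^*$ tends to $0$ at $p$. So $\partial_xH_-\le\rho/2$ in the strip once $\theta$ is small. Since $H_-=0$ on the line $x=\ell(t)$, on the left side of $W_w$ we get

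$$H_\theta\ge-\rho w/2-M\theta=-\rho w=\Phi .$$

By (7.2), the other sides of $W_w$ miss $Q_-$. Hence $H'$ is continuous, and therefore admissible.

On $\partial Q_-\cap W_w\subset C$ we have $H_\theta=0\ge\Phi$. So $H'$ has the boundary values of $H_-$. Moving right from any point of $Q_-\cap W_w$ we reach $C$, so $H_\theta\le0$ there. Consequently $H'=0$ on $Q_-\cap W_0$, which contains $Q_-\cap K_+$.

*Step 3: comparison.* Extend $H'$ by zero to $P$. Its gradient vanishes almost everywhere on $K_+$. So $H'+H_+$ is admissible on $P$, has the boundary values of $H^*$, and has entropy $\mathcal E(H')+\mathcal E(H_+)$. Since $\mathcal E(H^*)=\mathcal E(H_-)+\mathcal E(H_+)$, maximality of $H^*$ gives $\mathcal E(H')\le\mathcal E(H_-)$.

On the other hand, $\{H'\ne H_\theta\}$ lies in the strip, which has area $2\varepsilon w$. On this set $\nabla H'=(\rho,-\rho l)$. By (7.3),

$$\mathcal E(H')\ge\mathcal E(H_\theta)-2\varepsilon w\,C_1\rho^3\ge\mathcal E(H_-)+\theta\big(\Delta-4\varepsilon C_1M\rho^2\big).$$

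Hence $\Delta\le4\varepsilon C_1M\rho^2$ for every small $\rho$. This contradicts $\Delta>0$. ∎

It follows that the arctic curve of $Q_\pm$ is $\mathfrak A\cap P^\pm$. Near each of its points other than $p$, the pair $(Q_\pm,H_\pm)$ coincides with $(P,H^*)$. The point $p$ has become regular. So **$Q_\pm$ satisfy Assumption A and have fewer tacnodes than $P$.**

### 7.3 Making the pieces lattice polygons

The vertices of $Q_\pm$ may have large denominators. To cover every $n$, we enlarge the pieces.

**Lemma 12.** Suppose the collars are thin enough and $Q_\pm$ are good. Then there are lattice polygons $\widehat Q_\pm$, with $Q_\pm\subset\widehat Q_\pm\subset P$, whose limit shapes are $H_\pm$.

*Proof.* Consider the closed lattice triangles of $P$ whose horizontal edge lies in $\partial P\cap P^+$. By (2.1), in the interior of such a triangle $H^*$ lies strictly between two consecutive integers. By Lemma 10(2), the triangle misses $\Gamma\setminus\{p\}$.

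It also misses $p$. Indeed $p$ is not on its horizontal edge, and a line of direction $(l,1)$ through any other point of the triangle enters its interior. But $\Gamma$ is such a line near $p$.

So all these triangles lie in $P^+\setminus\Gamma$, and they miss $Q_-$ if the collar is thin.

Remove the triangles from $P^\circ$, and let $\widehat Q_-$ be the closure of the component containing $Q_-^\circ$. Each removal amounts to at most two crosscuts along non-horizontal lattice edges. A crosscut splits a Jordan domain into two Jordan domains. Hence $\widehat Q_-$ is a lattice polygon. It has the same horizontal sides as $Q_-$, and $H_-$ has natural boundary values on it.

Take $n$ such that $nQ_-$ is a lattice polygon. Every path system of $nQ_-$ is a path system of $n\widehat Q_-$. Let $\mathcal S_n$ be the set of these. By (c) for $Q_-$ and (7.1), a uniform element of $\mathcal S_n$ w.o.p. has all its paths at distance of order $n$ from $n(\widehat Q_-\setminus Q_-)$. Such an element is not in $\partial\mathcal S_n$.

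By Lemma 7, the uniform tiling of $n\widehat Q_-$ lies in $\mathcal S_n$ w.o.p. Its rescaled height function therefore converges to $H_-$ along these $n$. By (Q1), $H_-$ is the limit shape of $\widehat Q_-$. The construction of $\widehat Q_+$ is symmetric. ∎

As before, $\widehat Q_\pm$ satisfy Assumption A and have fewer tacnodes than $P$.

## 8. Proofs of Theorems 1 and 2

We prove (a)–(c) by induction on the number of tacnodes. If there are none, this is (Q2).

Let $P$ have a tacnode. Replacing $P$ by its smallest lattice multiple, we may assume it is a lattice polygon. This does not change the scaling (2.5). Choose any tacnode $p$ and put it in standard form.

The polygons $Q_\pm$ of Section 7.2 are good by induction. So Lemma 12 provides $\widehat Q_\pm$, and these are also good by induction. Put $D_n^\pm=n\widehat Q_\pm$, so that $D_n=nP$. Then (G1) holds by Lemma 12, (G2) holds by (7.1), and (G3) holds with $\sigma=0$.

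By Proposition 8, up to total variation distance $O(n^{-\infty})$,

$$H_n\ \text{has the law of}\ H_n^-+H_n^+\ \text{conditioned on }E_n,\qquad \mathbb P(E_n)\to F_2(0)>0. \tag{8.1}$$

Here $H_n^\pm$ are independent uniform height functions of $n\widehat Q_\pm$, extended by zero.

**(a)** This is Proposition 8(3). The two ways of labelling the paths agree, because the height between the two families is $0$.

**(c)** The estimates for $H_n^\pm$ still hold w.o.p. after conditioning on $E_n$. Apply them with $\delta/2$ and add them, using $H^*=H_-+H_+$. The liquid region of $P$ is the union of those of the two pieces, so (c) follows.

**(b)** Let $u$ be a regular point, say $u\in P^-$. It is a regular point of $\widehat Q_-$, at positive distance from $K_+$. So w.o.p. $H_n^+=0$ in a disc of radius of order $n$ about $nu$.

By Proposition 8(1), up to a negligible event, $E_n$ is determined by $H_n^+$ and by the values of $H_n^-$ outside such a disc. Since $H_n^+$ is independent of $H_n^-$, Lemma 6 shows that conditioning on $E_n$ does not change the limit at $u$. Now (8.1) gives (b). This completes the induction.

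**(d)** Choose disjoint discs about the given points. The rescaled paths at each point are determined by the heights in its own disc. At each point, the limit is unchanged by conditioning on events of probability bounded below that are determined outside that disc. This is Lemma 6 for regular points and Proposition 8(4) for tacnodes. Induction on the number of points gives (d).

This proves Theorem 1. In particular, every rational polygon satisfying Assumption A is good, so Theorem 2 follows from Proposition 8(3). ∎

## 9. Examples

**Every soft tacnode has a full critical window.** Take the pieces $Q_\pm$ of Section 7.2. Their boundaries meet only along two segments of $\partial P$, and both pieces lie on the same side of each segment. So their union remains a polygon after small translations.

By (7.2) and its reflection, the compact set $K_\mp\cap Q_\pm$ lies in the interior of $Q_\mp$. This gives the distance bound in (G2) for all shifts of size $O(n^{1/3})$. Theorem 2 therefore applies with any $\sigma\in\mathbb R$, along the $n$ for which $nQ_\pm$ are lattice polygons.

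**An explicit family.** Let $Q_-=\{|x|,|t|,|x-t|\le1\}$ be the regular hexagon. Its arctic curve $x^2-xt+t^2=3/4$ passes through $p=(13/14,\,1/7)$, with $l=3/8$. For rational $\kappa\in(3/4,4/3)$, let $Q_+$ be the image of $Q_-$ under the homothety with centre $p$ and ratio $-\kappa$.

The overlap of the two hexagons lies in $\{x>\frac12,\ x-t>\frac12\}$. There $K(Q_-)$ coincides with the filled ellipse and misses $\partial Q_-$. The symmetric statement holds for $Q_+$. So (G1) and (G2) hold.

By Proposition 8(2) and (Q1), the arctic curve of the rational polygon $Q_-\cup Q_+$ consists of two ellipses tangent at $p$, and Assumption A holds. The limit at $p$ is $\mathcal T^{\kappa^{-2},\,0}$.
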